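\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\OO}{{\cal O}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cU}{{\cal U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{{\sf a}}
\newcommand{\sd}{{\sf d}}
\newcommand{\se}{{\sf e}}
\newcommand{\cN}{{\sf c}_N}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\TW}{TW}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title{Tracy--Widom Asymptotics of the Free Energy in\\ Normal Matrix Models with Merging Singularity}
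\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the normal matrix model with a general real-analytic potential whose droplet is connected and has a double point, formed either when a hole is enclosed or when two components meet. We prove that, through the critical window, the partition function equals the analytic continuation of its expansion from the smooth side, multiplied by the GUE Tracy--Widom distribution function, with relative error $\OO(N^{-1/3})$. At a tangency of order $2m$ the universal factor is the tau function of the $m$-th member of the Painlev\'e~II hierarchy. We also find the critical corrections to the planar orthogonal polynomials and to their norming constants. When two components meet, these contain an oscillating Hastings--McLeod term. The proof needs no contour orthogonality. Its main tool is an integral equation on a surface that covers the neck of the droplet twice.
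\end{abstract}

\section{Introduction and Main Results}

Let $Q$ be a confining potential on the complex plane and let $N>0$. The eigenvalues of an $n\times n$ random normal matrix in the potential $NQ$ form a two-dimensional Coulomb gas with partition function
\begin{equation}\label{Z}
Z_{n,N}=\int_{\CC^n}\prod_{i<j}|z_i-z_j|^2\prod_{j=1}^n\ee^{-NQ(z_j)}\,\dd A(z_j)=n!\prod_{j=0}^{n-1}h_j .
\end{equation}
Here $\dd A$ is area measure and $h_j=\|p_j\|^2$, where $p_j$ is the monic orthogonal polynomial of degree $j$ in $L^2(\ee^{-NQ}\dd A)$. As $n,N\to\infty$ with $t=n/N$ fixed, the particles fill a compact set, the droplet, which evolves in $t$ by Laplacian growth \cite{HM}.

For droplets with smooth boundary, an expansion of the free energy $\log Z_{n,N}$ down to the constant term was predicted in \cite{JMP,ZW}. The coefficient of $\log N$ should contain $-\frac1{12}$ times the Euler characteristic of the droplet. The terms up to order $N$ are known in great generality \cite{LS}. The full prediction has been verified for rotation invariant potentials \cite{BKS,ACC} and for explicit potentials with a point charge \cite{BSY,BYY}. For real-analytic $Q$ and a smooth outer boundary, Hedenmalm and Wennman \cite{HW} expanded $p_n$ and $h_n$ to all orders. Local statistics at smooth boundary points are universal \cite{HW,CW}.

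These expansions do not apply when the droplet changes its topology by forming a double point. In one dimension the analogous event is the closing of a gap in the spectrum. There the partition function acquires a Tracy--Widom factor, as shown by Baik, Deift and Johansson \cite{BDJ} for the Gross--Witten model and by Bleher and Its \cite{BI05} for the quartic Hermitian model. Physicists have predicted that the same Painlev\'e~II structure governs the normal matrix model \cite{LBW}.

In the plane, the rigorous results on this prediction that we know of concern the potential
\begin{equation}\label{onecharge}
Q(z)=|z|^2-2c\log|z-a|,\qquad a,c>0,
\end{equation}
and its close relatives. For \eqref{onecharge} the planar orthogonality can be rewritten as orthogonality on a contour. Using this, Balogh, Bertola, Lee and McLaughlin \cite{BBLM} found the Hastings--McLeod function in the asymptotics of $p_n$, and Kr\"uger, Lee and Yang \cite{KLY} obtained the local correlation kernel at the merging point. In the free energy of the same model, the Tracy--Widom distribution appears through a duality with the Laguerre ensemble; see Byun, Seo and Yang \cite{BSY}. Neither device is available for a general potential. The general results of \cite{AKMW} on singular points concern local limits, not the free energy.

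In this paper we prove that the Tracy--Widom factor is universal.

Fix $t_c>0$ and write $\Delta=\partial\bar\partial$. Let $Q:\CC\to\RR\cup\{+\infty\}$ be lower semicontinuous with $\liminf_{z\to\infty}Q(z)/\log|z|^2>t_c$. Let $\sigma$ be its equilibrium measure of mass $t_c$, let $S$ be the support of $\sigma$, and let $\Omega$ be the unbounded component of $\CC\setminus S$. We assume that $Q$ is real-analytic with $\Delta Q>0$ near $S$. Then $\dd\sigma=\pi^{-1}\Delta Q\,1_S\,\dd A$, and for a suitable constant the $C^1$ function
\[
\check Q(z)=2\int\log|z-z'|\,\dd\sigma(z')+{\rm const}
\]
satisfies $\check Q\le Q$, with equality on $S$ \cite{HM}. We make two further assumptions.
\begin{itemize}
\item[(A1)] $Q>\check Q$ on $\CC\setminus S$.
\item[(A2)] $S$ is connected, and it is locally one side of a real-analytic arc at all boundary points but one, a double point on $\partial\Omega$. After a translation and a rotation this point is $0$, and near $0$
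\[
S=\{x+\ii y:\ g_-(x)\le y\le g_+(x)\},\qquad g_+(x)-g_-(x)=\kappa x^{2m}+\OO(x^{2m+1}).
\]
Here $g_\pm$ are real-analytic, $g_\pm(0)=g_\pm'(0)=0$, $\kappa>0$ and $m\ge1$, and the upper side belongs to $\Omega$.
\end{itemize}
By Sakai's theorem \cite{Sa}, every double point has this form; the generic case is $m=1$. There are two possibilities. In case (H) the lower side belongs to a hole, that is, a bounded component of $\CC\setminus S$. In case (T) it belongs to $\Omega$, so that two parts of the droplet touch.

Let $\phi$ map $\Omega$ conformally onto $\{|w|>1\}$, with $\phi(\infty)=\infty$ and $\phi'(\infty)>0$. Let $w_+$ and $\omega_+$ be the limits of $\phi$ and $|\phi'|$ at $0$ from above. In case (T) define $w_-$ and $\omega_-$ by the limits from below; in case (H) put $\omega_-=0$. The length scale and the scaled time are
\begin{equation}\label{scales}
\eps:=\big(2\kappa\Delta Q(0)N\big)^{-\frac1{2m+1}},\qquad s:=\omega N\eps\,(t-t_c),\qquad \omega:=\omega_++\omega_-,\qquad t=\frac nN .
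\end{equation}

To state the results we recall the Tracy--Widom functions. Put
\begin{equation}\label{airy}
\Ai_m(x):=\frac1{2\pi}\int_{\RR+\ii}\exp\Big(\ii\frac{\xi^{2m+1}}{2m+1}+\ii x\xi\Big)\dd\xi,\qquad A_s(x):=\Ai_m(x+s).
\end{equation}
Let $H_s$ be the operator on $L^2(0,\infty)$ with kernel $\Ai_m(x+y+s)$, and define
\begin{equation}\label{TW}
\TW_m(s):=\det(I-H_s^2),\qquad r(s):=\frac{\dd}{\dd s}\log\TW_m(s),\qquad q(s):=\big((I-H_s^2)^{-1}A_s\big)(0).
\end{equation}
For $m=1$, $\TW_1$ is the GUE Tracy--Widom distribution function and $q$ is the Hastings--McLeod solution of $q''=sq+2q^3$ \cite{TW}. For $m\ge2$, $\TW_m$ is a tau function of the $m$-th member of the Painlev\'e~II hierarchy \cite{LMS,CCG}.

\begin{thm}\label{main}
Assume (A1) and (A2). There exist $\delta>0$, real-analytic functions ${\cal F}_0,{\cal F}_1,{\cal F}_2$ on $[t_c-\delta,t_c+\delta]$, and numbers $C_N$ independent of $n$, with the following property. For every $L>0$, as $N\to\infty$,
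\begin{equation}\label{mainformula}
\log\frac{Z_{n,N}}{n!}=C_N+\frac n2\log\frac{2\pi^3}{N}+N^2{\cal F}_0(t)+N{\cal F}_1(t)+{\cal F}_2(t)+\log\TW_m(s)+\OO\big(N^{-\frac1{2m+1}}\big),
\end{equation}
uniformly over all $n$ with $s\ge-L$ and $t\le t_c+\delta$.
\end{thm}

The functions ${\cal F}_j$ are given in \eqref{Fj}. The range of the theorem contains both the critical window and a macroscopic interval of times at which the droplet is smooth and $\TW_m(s)\to1$. So the smooth expansion can be continued up to and past the singularity, and the whole effect of the merging on $Z_{n,N}$ is the factor $\TW_m(s)$. In particular, the singularity creates no additional multiple of $\log N$.

The next theorem describes the orthogonal polynomials. Although $\partial\Omega$ touches itself or a hole, Laplacian growth can be run from it in both directions of time (Lemma~\ref{flow}). This gives immersed analytic curves $\Gamma_t$, with exterior conformal maps $\phi_t(z)\sim z/\rho_t$ onto $\{|w|>1\}$. Let
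\[
\Phi_t(z)=t\log z+\tfrac12\ell(t)+\OO(1/z),\qquad \ell(t)\in\RR,
\]
be holomorphic outside $\Gamma_t$ with $2\re\Phi_t=Q$ on $\Gamma_t$. Let $\sa_t$ be holomorphic and zero-free outside $\Gamma_t$, positive at $\infty$, with $|\sa_t|^2=|\phi_t'|\sqrt{\Delta Q}$ on $\Gamma_t$. Put
\begin{equation}\label{defE}
E_n:=\sa_t\,\ee^{N\Phi_t}=\se_nz^n+\OO(z^{n-1}),\qquad \cN:=\sqrt{2\pi^3/N}.
\end{equation}
For smooth droplets $p_n\sim E_n/\se_n$ and $h_n\sim\cN/\se_n^2$ \cite{HW}.

\begin{thm}\label{main2}
Assume (A1) and (A2), and let $s$ stay bounded. Put
\begin{equation}\label{defX}
X_\pm:=\sqrt{\omega_+\omega_-}\;q(s)\,\ee^{\pm\ii\vartheta_n}-\omega_\pm r(s).
\end{equation}
In case (T), $\vartheta_n$ is the phase defined in \eqref{defsigma}, which satisfies $\vartheta_{n+1}-\vartheta_n=\arg(w_-/w_+)$. In case (H), $X_+=-\omega_+r(s)$ and $X_-=0$. Then
\begin{equation}\label{hn}
h_n=\frac{\cN}{\se_n^2}\Big(1+\eps\,\omega\,r(s)-2\eps\sqrt{\omega_+\omega_-}\;q(s)\cos\vartheta_n+\OO(\eps^2)\Big),
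\end{equation}
and, uniformly on compact subsets of $\Omega$,
\begin{equation}\label{pn}
p_n(z)=\frac{E_n(z)}{\se_n}\Big(1+\eps\sum_\pm\frac{w_\pm X_\pm}{\phi(z)-w_\pm}+\OO(\eps^{3/2})\Big).
\end{equation}
\end{thm}

The oscillating term in case (T) is a planar counterpart of the oscillation of recurrence coefficients in Hermitian models \cite{BI03,BE}. It cancels in the free energy.

\begin{remark}{\bf Examples.}
The potential \eqref{onecharge} with $t_c=a(a+2\sqrt c)$ is in case (H), with $m=1$, $\kappa=a/(2b_c\sqrt c)$ and $\omega=1/b_c$, where $b_c=a+\sqrt c$ is the merging point. Then $s$ is exactly the parameter of \cite{KLY}. The bracket in \eqref{pn} becomes $1-\eps r(s)/(z-b_c)$, in agreement with \cite{BBLM}.

Both cases occur for every $m$. Given a compact set $S$ of the shape (A2), the function $\frac2\pi\int_S\log|z-z'|\,\dd A(z')$ continues real-analytically from the interior of $S$ to a small closed neighbourhood of $S$. Take $Q$ to be this continuation there and $+\infty$ elsewhere.
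\end{remark}

\begin{remark}{\bf What is not proved.}
The number $C_N$ is fixed by the free energy at any single time in $(t_c,t_c+\delta]$. Its evaluation is the problem of \cite{ZW} for smooth droplets, and we do not address it. We do not treat cusps or disconnected droplets, and we need $s$ to be bounded below.

The following comparison is therefore only heuristic. By \cite{DIK},
\[
\log\TW_1(s)=-\tfrac1{12}|s|^3-\tfrac18\log|s|+\tfrac1{24}\log2+\zeta'(-1)+o(1),\qquad s\to-\infty .
\]
At $|s|\asymp N^{2/3}$ the first term describes a third order phase transition. The second gives $-\frac1{12}\log N$, which matches the change of the Euler characteristic by one.
\end{remark}

Two ideas drive the proof. First, the function $E_n$ lives naturally on a surface that covers the neck of the droplet twice. We add up its two branches and correct them by solving an integral equation, whose scaling limit involves $H_s$. This plays the role that the Borodin--Okounkov formula \cite{BO} plays for Toeplitz determinants. Second, $h_n$ is a minimum, so a defect in orthogonality enters it only quadratically. This makes it possible to add up order $N$ norming constants with total error $o(1)$. The function $E_n$ is taken from \cite{HW}, and the integration by parts in Lemma~\ref{ortho} follows the ansatz of Hedenmalm \cite{He}.

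{\bf Structure of the rest of the paper:} Section~\ref{sec2} sets up the geometry and solves the integral equation. Section~\ref{sec3} builds an approximate orthogonal polynomial from the solution and proves Theorem~\ref{main2}. Section~\ref{sec4} proves Theorem~\ref{main}. Appendix~\ref{appA} constructs the curves $\Gamma_t$, and Appendix~\ref{appB} collects the facts we need about $H_s$.

\section{The Two-Sheeted Neck and the Integral Equation}\label{sec2}

Throughout, $\tau:=t-t_c$, $s\ge-L$, $\tau\le\delta$, and $N$ is large. The small constant $\delta$ is chosen last and does not depend on $L$. Constants $C$ may depend on $L$, and $c$ now denotes a small positive constant. We write
\[
\sd:=\ee^{-cs_+},\qquad s_+:=\max(s,0),
\]
where $c$ may decrease from line to line. The symbol $\OO(N^{-\infty})$ means smaller than every power of $1/N$. By \eqref{scales}, $|\tau|\asymp|s|\eps^{2m}$ and $\eps^{-3}\le CN$.

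\subsection{The surface and the $g$-function}

Since $S$ is connected, $\Omega\cup\{\infty\}$ is simply connected. By (A2) and reflection, $f:=\phi^{-1}$ extends to a disc $\cR_0=\{|w|>1-\eta_0\}\cup\{\infty\}$ with $f'\ne0$. We regard $\cR_0$ as a surface spread over the $z$-sphere by the projection $\pr=f$. In case (H) the hole is bounded by an analytic Jordan curve. We let $\cR_1$ be a small neighbourhood of its closure, with $\pr$ the inclusion. Let $\cR$ be $\cR_0$ in case (T), and the disjoint union of $\cR_0$ and $\cR_1$ in case (H). Put $\chi=1$ on $\cR_0$ and $\chi=0$ on $\cR_1$.

We use $z$ as the local coordinate on $\cR$. For small $\eta_0$ every point of the plane has at most two preimages, and $0$ has exactly two. For a function $u$ on $\cR$ we denote its two branches near $0$ by $u_+$ and $u_-$; the branch $\pm$ is the one attached to the arc $y=g_\pm(x)$. Thus $\chi_+=1$, while $\chi_-=1$ in case (T) and $\chi_-=0$ in case (H). We write $\pr_*u(z)$ for the sum of the values of $u$ over $z$.

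On $\Omega$ we have $\check Q=2\re\Phi_{t_c}$. As $Q\circ f$ is analytic on the unit circle, $\Phi_{t_c}$ continues to $\cR_0$. The difference $Q-2\re\Phi_{t_c}$ vanishes together with its gradient on that circle.

\begin{lemma}\label{flow}
After shrinking $\eta_0$, there are conformal maps $\phi_t$ of $\cR_0$ into the sphere, real-analytic in $t$ near $t_c$, with $\phi_{t_c}=\phi$ and $\phi_t(z)\sim z/\rho_t$, $\rho_t>0$, such that the following holds. If
\begin{equation}\label{Phit}
\Phi_t:=\Phi_{t_c}+\int_{t_c}^t\log\phi_{t'}\,\dd t',
\end{equation}
then $Q-2\re\Phi_t$ and its gradient vanish on $\Gamma_t:=\{|\phi_t|=1\}$. The curve $\Gamma_t$ moves outwards with normal speed $|\phi_t'|/(2\Delta Q)$.
\end{lemma}

The proof is in Appendix~\ref{appA}. Expanding \eqref{Phit} at $\infty$ gives
\begin{equation}\label{ellprime}
\ell'(t)=-2\log\rho_t .
\end{equation}
On $\cR_1$ all objects are independent of $t$. There $\phi_t$ maps the hole conformally onto $\{|w|>1\}\cup\{\infty\}$, and $\Phi_t$ is holomorphic with $2\re\Phi_t=\check Q$ in the hole. The function $\sa_t$ is holomorphic and zero-free, with $|\sa_t|^2=|\phi_t'|\sqrt{\Delta Q}$ on the boundary of the hole. With these conventions $\partial_t\Phi_t=\chi\log\phi_t$ on $\cR$. The function $E:=\sa_t\ee^{N\Phi_t}$ is single-valued on $\cR$ because $Nt=n$. We drop the index $t$ from $\sa_t$, and we also use $w=\phi_t$ as a coordinate on each component of $\cR$.

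Near $\{|w|=1\}$ there is a real-analytic function $V$, positive for $|w|>1$, with $V^2=Q-2\re\Phi_t$. It satisfies
\begin{equation}\label{V}
|E|^2\ee^{-NQ}=|\sa|^2\ee^{-NV^2};\qquad |\nabla V|=\sqrt{2\Delta Q}\quad\text{and}\quad\sqrt2\,\frac{\phi_t'}{\phi_t}\,\bar\partial V=|\sa|^2\quad\text{on }|w|=1.
\end{equation}
Define the collar $\cU:=\{|V|<N^{-2/5}\}\subset\cR$. By (A1) and the growth of $Q$, if $\eta_0$ and $\delta$ are small then
\begin{equation}\label{offcollar}
Q-2\re\Phi_t\ge N^{-4/5}\ \text{ on }\cR\setminus\cU,\qquad Q-2\re\Phi_t\ge c\log|z|\ \text{ for large }|z| .
\end{equation}

\subsection{The phase near the merging point}

Let $\Theta_t:=\Phi_{t,+}-\Phi_{t,-}$. Take first $t=t_c$. On the arc $y=g_+(x)$ we have $\Phi_+'=\partial Q$, and therefore
\[
\Theta'=\partial(Q-2\re\Phi_-)=2V_-\partial V_-=-2\ii\kappa\Delta Q(0)\,x^{2m}\big(1+\OO(x)\big).
\]
Since $\Theta'$ is holomorphic,
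\begin{equation}\label{Thetaprime}
\Theta_{t_c}'(z)=-2\ii\kappa\Delta Q(0)\,z^{2m}\big(1+\OO(z)\big),\qquad \re\Theta_{t_c}(0)=0.
\end{equation}
On $\cR_0$ we have $\log\phi_\pm(z)=\log w_\pm\mp\ii\omega_\pm z+\OO(z^2)$. Hence \eqref{Phit} gives
\begin{equation}\label{Theta}
\Theta_t(z)=\ii\beta_t-\ii\Big(\frac{2\kappa\Delta Q(0)}{2m+1}z^{2m+1}+\omega\tau z\Big)+\OO\big(|z|^{2m+2}+|\tau||z|^2+\tau^2\big),
\end{equation}
where $\ii\beta_t:=\Theta_{t_c}(0)+\tau\,\partial_t\Theta_t(0)|_{t=t_c}$ is purely imaginary. Define
\begin{equation}\label{defsigma}
J:=\frac{E_-}{E_+},\qquad \theta(\xi):=\frac{\xi^{2m+1}}{2m+1}+s\xi,\qquad \varsigma:=\frac{\sa_{t_c,-}(0)}{\sa_{t_c,+}(0)}\,\ee^{-\ii N\beta_t},\qquad\vartheta_n:=\arg\varsigma .
\end{equation}
The modulus of $\varsigma$ is a fixed positive number. In case (T) it equals $\sqrt{\omega_-/\omega_+}$, and increasing $n$ by one multiplies $\varsigma$ by $w_-/w_+$.

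Let $\alpha:=\tan\frac{\pi}{4(2m+1)}$ and $y_0:=\max(\eps,\tau_+^{2/3})$. For a small fixed $\eta>0$ define the contours
\[
\gamma_\pm:=\{x\pm\ii\max(y_0,\alpha|x|):\ |x|\le\eta\},
\]
oriented from left to right.

\begin{lemma}\label{Jbound}
For $z=\eps\xi\in\gamma_\pm$ we have $|J^{\pm1}|\le C\sd\,\ee^{-c|\xi|}$. If $\tau\le\eps^{3/2}$, then also
\[
\big|J^{\pm1}-\varsigma^{\pm1}\ee^{\pm\ii\theta(\xi)}\big|\le C\eps\,\sd\,\ee^{-c|\xi|}.
\]
\end{lemma}

\begin{proof}
We treat $\gamma_+$; the other contour is symmetric. On $\gamma_+$,
\[
\im z\ge c|z|,\qquad \im z^{2m+1}\ge c|z|^{2m+1}-Cy_0^{2m+1},\qquad y_0^{2m+1}\le\eps^{2m+1}+\tau^2 .
\]
Let $\tau\ge0$. For small $\eta$, the first two error terms in \eqref{Theta} are absorbed by $|z|^{2m+1}+\tau|z|$. For small $\delta$ so is $\tau^2$, because $\tau|z|\ge\tau^{5/3}$. If $\tau<0$, then $N|\tau z|\le C|\xi|$ and $N\tau^2\le C$. In both cases
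\[
N\re\Theta_t\ge c\big(|\xi|^{2m+1}+s_+|\xi|\big)-C .
\]
Since $|\xi|\ge1$, the first bound follows. The same estimate holds for $\im\theta(\xi)$.

By \eqref{Theta} and \eqref{scales}, $J=\varsigma\exp\big(\ii\theta(\xi)+\OO(\eps(1+|s|+|\xi|)^{2m+2})\big)$. The second bound follows from $|\ee^X-\ee^Y|\le|X-Y|\max(|\ee^X|,|\ee^Y|)$.
\end{proof}

Lift $\gamma_+$ to the branch $+$ and $\gamma_-$ to the branch $-$, and let $\gamma\subset\cR$ be the union of the lifts. Over $|x|\le\eta$, both branches of $\cU$ lie in
\[
|y|\le C\big(N^{-2/5}+|\tau|+x^2\big)\le\tfrac12\max(y_0,\alpha|x|).
\]
Consequently $\gamma\subset\{|w|>1\}$. Let $\varrho$ be the distance on $\cR$ to the nearer of the two points over $0$. Then on $\cU$, and on its reflection in $|w|=1$,
\begin{equation}\label{distance}
{\rm dist}(\,\cdot\,,\gamma)\ge c(\eps+\varrho).
\end{equation}

\subsection{The integral equation}

On each component of $\cR$ we look for a function of the form
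\begin{equation}\label{defF}
F(w)=\chi+\frac1{2\pi\ii}\int\mu(w')\Big(\frac1{w'-w}-\frac1{w'}\Big)\dd w',
\end{equation}
where the integral runs over the part of $\gamma$ in that component. Such a function is holomorphic on the whole $w$-sphere off $\gamma$, and it equals $\chi$ at $w=0$. Its jump across $\gamma$, upper value minus lower value, is $\mu$. We require
\begin{equation}\label{jump}
\mu=JF_-\ \text{ on }\gamma_+,\qquad \mu=-J^{-1}F_+\ \text{ on }\gamma_- .
\end{equation}
This makes sense because the branch $F_\mp$ has no jump on $\gamma_\pm$. We write $F(\infty)$ for the value at $\infty\in\cR_0$.

\begin{prop}\label{solve}
The problem \eqref{defF}, \eqref{jump} has a solution with $|\mu(z)|\le C\sd\,\ee^{-c|z|/\eps}$. On $\cU$ and on its reflection,
\begin{equation}\label{Fbounds}
|\partial^k(F-\chi)|\le C\sd\,\eps\,(\eps+\varrho)^{-k-1},\qquad k=0,1,2.
\end{equation}
For those of $\gamma_\pm$ that lie on $\cR_0$,
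\begin{equation}\label{moments}
\frac1{2\pi\ii}\int_{\gamma_\pm}\mu\,\frac{\dd w}{w}=-\eps X_\pm+\OO(\eps^2\sd).
\end{equation}
In particular $F(\infty)=1+\eps(X_++X_-)+\OO(\eps^2\sd)$.
\end{prop}

\begin{proof}
Let $u_\pm$ be the restriction of $F_\pm$ to $\gamma_\mp$. The problem is then a linear equation $u=(1,\chi_-)+Ku$ for $u=(u_+,u_-)\in L^\infty$. In the variable $\xi=z/\eps$, the kernel in \eqref{defF} is
\[
\frac{\dd\xi'}{\xi'-\xi}+\OO(\eps)\,\dd\xi'
\]
between points of the same branch. Between points of different branches it is $\OO(\eps)\,\dd\xi'$. In the first case $|\xi'-\xi|\ge2$, so Lemma~\ref{Jbound} gives $\|K\|\le C\sd$.

If $\tau>\eps^{3/2}$, then $s\ge c\eps^{-1/2}$ and $\sd=\OO(N^{-\infty})$. The Neumann series gives a bounded solution. Both sides of \eqref{moments} are then $\OO(\eps^2\sd)$, by Lemma~\ref{Jbound} and Lemma~\ref{airylemma}.

Let $\tau\le\eps^{3/2}$. The rescaled contours are now parts of the fixed contours $\widehat\gamma_\pm=\{x\pm\ii\max(1,\alpha|x|):x\in\RR\}$. Extend $K$ by zero to $L^\infty(\widehat\gamma_-)\oplus L^\infty(\widehat\gamma_+)$. By Lemma~\ref{Jbound}, $\|K-K_s\|\le C\eps\sd$, where
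\[
(K_su)_\pm(\xi):=\pm\frac{\varsigma^{\pm1}}{2\pi\ii}\int_{\widehat\gamma_\pm}\frac{\ee^{\pm\ii\theta(\xi')}u_\mp(\xi')}{\xi'-\xi}\,\dd\xi',\qquad\xi\in\widehat\gamma_\mp .
\]
Here we also used that $|\xi'-\xi|\ge c/\eps$ when $\xi$ lies beyond the ends of the finite contour.

For $\pm\im\zeta>0$ we have $1/\zeta=\mp\ii\int_0^\infty\ee^{\pm\ii x\zeta}\dd x$. Hence $K_s=MM'$, where
\[
(M'u)_\pm(x)=\frac{\varsigma^{\pm1}}{2\pi}\int_{\widehat\gamma_\pm}\ee^{\pm\ii(\theta(\xi)+x\xi)}u_\mp(\xi)\,\dd\xi,\qquad
(M\varphi)_\pm(\xi)=-\int_0^\infty\ee^{\mp\ii x\xi}\varphi_\pm(x)\,\dd x .
\]
Since $|\im\xi|\ge1$ on the contours, $M':L^\infty\to L^2(0,\infty)^2$ and $M:L^2(0,\infty)^2\to L^\infty$ are bounded uniformly in $s\ge-L$. By \eqref{airy},
\[
(M'M\varphi)_\pm=-\varsigma^{\pm1}H_s\varphi_\mp .
\]
By Lemma~\ref{airylemma}, $\|H_s\|\le\|H_{-L}\|<1$. So $I-M'M$ has a uniformly bounded inverse, and therefore so does $I-K_s$. It follows that $I-K$ is invertible for large $N$, and that $u=u^0+\OO(\eps\sd)$ with $u^0=(I-K_s)^{-1}(1,\chi_-)$.

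The pair $\varphi=M'u^0$ satisfies
\[
\varphi_+=\varsigma(\chi_-A_s-H_s\varphi_-),\qquad \varphi_-=\varsigma^{-1}(A_s-H_s\varphi_+).
\]
Thus $(I-H_s^2)\varphi_+=\varsigma\chi_-A_s-H_sA_s$ and $(I-H_s^2)\varphi_-=\varsigma^{-1}A_s-\chi_-H_sA_s$. By \eqref{TW} and Lemma~\ref{airylemma},
\[
\varphi_+(0)=\varsigma\chi_-q(s)-r(s),\qquad\varphi_-(0)=\varsigma^{-1}q(s)-\chi_-r(s).
\]
In other words, $\omega_\pm\varphi_\pm(0)=X_\pm$. On $\cR_0$ we have $\dd w/w=(\mp\ii\omega_\pm+\OO(\eps|\xi|))\,\eps\,\dd\xi$ along $\gamma_\pm$. Also $\int_{\gamma_\pm}\mu\,\dd\xi=\pm2\pi\varphi_\pm(0)+\OO(\eps\sd)$. This proves \eqref{moments}.

In both ranges of $\tau$, the bound on $\mu$ follows from Lemma~\ref{Jbound} and $\|u\|_\infty\le C$. It gives $\int_\gamma|\mu||\dd z|\le C\eps\sd$, and with \eqref{distance} this yields \eqref{Fbounds}. The formula for $F(\infty)$ follows from \eqref{defF} and \eqref{moments}.
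\end{proof}

\section{The Approximate Orthogonal Polynomial: Proof of Theorem \ref{main2}}\label{sec3}

Norms and inner products without an index refer to $L^2(\ee^{-NQ}\dd A)$. We use two bounds for a polynomial $p$ of degree at most $n$. The first is the standard consequence of the sub-mean value inequality \cite{AHM},
\begin{equation}\label{pointwise}
|p|^2\ee^{-NQ}\le CN\|p\|^2\quad\text{near }S .
\end{equation}
For the second, note that $p/E$ is holomorphic on $\cR_0$, including $\infty$. Average Cauchy's formula over the circles $1<|w|<1+N^{-1/2}$, on which $\ee^{-NV^2}\asymp1$. For fixed $R>1$ this gives
\begin{equation}\label{exterior}
|p/E|\le C_R\,\cN^{-1/2}\|p\|\quad\text{on }\{R\le|w|\le\infty\}\subset\cR_0 .
\end{equation}

\subsection{Gluing the two branches}

\begin{lemma}\label{glue}
There is a polynomial $P$ of degree $n$, with leading coefficient $\se_nF(\infty)$, such that
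\begin{equation}\label{Papprox}
\big\|P-\pr_*(1_{\cU}EF)\big\|=\OO(N^{-\infty}).
\end{equation}
If $s$ is bounded, then $P/E=F+\OO(\ee^{-cN})$ on each compact subset of $\Omega\setminus\{|z|\le2\eta\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the cut.} On each component of $\cR$ we draw a simple closed curve in $\{|w|<1\}$. On the branch $\pm$ it follows $\gamma_\mp$. From the two ends of $\gamma_\mp$ it runs vertically to the middle of the neck, $y=(g_++g_-)/2$. It then continues in $|x|>\eta$ through the interior of $S$, close to the boundary. Let $\lambda$ be the part of these curves other than $\gamma_\mp$. It does not depend on $t$ or $N$.

We claim that $2\re\Phi_{t_c}<\check Q$ on $\lambda$. In the interior of $S$ this holds because $\check Q=Q=2\re\Phi_{t_c}+V^2$ and $V\neq0$. On the branch $+$ there remain the vertical segments below the arc $y=g_-(x)$. There $\check Q=2\re\Phi_{t_c,-}$, so we need $\re\Theta_{t_c}<0$. This is true on the arc itself. It remains true below the arc, because $\partial_y\re\Theta_{t_c}>0$ on these segments by \eqref{Thetaprime} and the choice of $\alpha$. The branch $-$ is symmetric. Hence there is $c_0>0$ such that, for all small $\delta$,
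\begin{equation}\label{smallonlambda}
|EF|\le C\ee^{N(\check Q/2-c_0)}\quad\text{on }\lambda .
\end{equation}

\emph{Step 2: cancellation of jumps.} Let $\cR^\circ\subset\cR$ be the region outside these curves in the coordinate $w$. It contains $\cU$ and $\gamma$. Put $\widetilde P:=\pr_*(1_{\cR^\circ}EF)$. Near $0$,
\[
\widetilde P=\begin{cases}E_+F_+&\text{above }\gamma_+,\\ E_+F_++E_-F_-&\text{between }\gamma_-\text{ and }\gamma_+,\\ E_-F_-&\text{below }\gamma_- .\end{cases}
\]
The jump of $\widetilde P$ is $E_+\mu-E_-F_-$ on $\gamma_+$ and $E_+F_++E_-\mu$ on $\gamma_-$. Both vanish by \eqref{jump}. So the distribution $\nu:=\bar\partial\widetilde P$ is a measure on the projection of $\lambda$, with density bounded as in \eqref{smallonlambda}.

Moreover $|F|\le C+C\int_\gamma|\dd z'|/|z-z'|$, which is locally square integrable, uniformly in $n$ and $N$. By \eqref{offcollar}, $\|\widetilde P-\pr_*(1_\cU EF)\|=\OO(N^{-\infty})$.

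\emph{Step 3: correction.} Choose polynomials $T$ of degree $\lfloor(t_c-\delta)N\rfloor\le n$ whose zeros lie in $S$ and are asymptotically distributed as $\sigma/t_c$. Normalize them so that $\frac2N\log|T|\to(1-\delta/t_c)\check Q$ in $L^1_{\rm loc}$. The function $\check Q$ is Lipschitz and bounded below. By Hartogs' lemma, $\frac2N\log|T|\le\check Q+C\delta$ on $\CC$ for large $N$.

By the $L^1$ convergence there is a finite set, $\delta$-dense in $\pr\lambda$, on which $\frac2N\log|T|\ge\check Q-C\delta$. For $z'\in\pr\lambda$, let $T_{z'}$ be the translate of $T$ that moves a nearest point of this set to $z'$. Then
\[
|T_{z'}(z)/T_{z'}(z')|\le\exp\big(\tfrac N2(\check Q(z)-\check Q(z'))+CN\delta\big),
\]
with $C$ depending only on $Q$. Put
\[
U(z):=\frac1\pi\int\frac{T_{z'}(z)}{T_{z'}(z')}\,\frac{\dd\nu(z')}{z-z'} .
\]
Then $\bar\partial U=\nu$ and $U=\OO(z^{n-1})$ at infinity. For small $\delta$,
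\[
|U(z)|\le C\ee^{N(\check Q(z)/2-c_0/2)}\int_{\lambda}\frac{|\dd z'|}{|z-z'|} .
\]
Since $\check Q\le Q$ and $Q-\check Q\ge c\log|z|$ at infinity, $\|U\|$ is exponentially small. The function $P:=\widetilde P-U$ is entire and behaves like $\se_nF(\infty)z^n$ at infinity, so it is the required polynomial.

For the last assertion, on such a compact set $\widetilde P=EF$ and $|E|=\ee^{N\check Q/2+o(N)}$.
\end{proof}

\subsection{Approximate orthogonality}

Let $F^*(w):=\overline{F(1/\bar w)}$. It is holomorphic on $\cU\cup\{|w|\ge1\}$ and equals $\chi$ at $w=\infty$. On $\cU$ define
\begin{equation}\label{defB}
D:=|\sa|^2\,\overline F-\sqrt2\,\frac{\phi_t'}{\phi_t}F^*\,\bar\partial V,\qquad B:=\frac{D}{2V\bar\partial V}.
\end{equation}
By \eqref{V}, $D$ vanishes on $|w|=1$, so $B$ is smooth. Its first derivatives are bounded by the derivatives of $D$ of order at most two along the normal segment to the circle.

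Write $B=B_0+B_1$, where $B_0$ is obtained by replacing $F$ with $\chi$. Then $B_0$ vanishes on $\cR_1$. On $\cR_0$ it is real-analytic in $(t,z)$ and has no other dependence on $N$. By \eqref{Fbounds},
\begin{equation}\label{B1}
|B_1|+|\bar\partial B_1|\le C\sd\,\eps\,(\eps+\varrho)^{-3}.
\end{equation}
We will combine this with the elementary bound
\begin{equation}\label{collarint}
\int_\cU(\eps+\varrho)^{-k}\ee^{-NV^2/2}\dd A\le C\cN\,\eps^{1-k},\qquad k>1 .
\end{equation}

\begin{lemma}\label{ortho}
For every polynomial $p$ of degree at most $n$,
\begin{equation}\label{key}
\langle p,P\rangle=\cN\,\frac pE(\infty)+\frac1N\int_\cU\frac pE\,\bar\partial B\,\ee^{-NV^2}\dd A+\OO(N^{-\infty})\|p\| .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Papprox} and \eqref{V}, up to the stated error $\langle p,P\rangle$ equals
\[
\int_\cU\frac pE\,|\sa|^2\overline F\,\ee^{-NV^2}\dd A=\sqrt2\int_\cU\frac pE\,F^*\frac{\phi_t'}{\phi_t}\,\bar\partial V\,\ee^{-NV^2}\dd A+\int_\cU\frac pE\,D\,\ee^{-NV^2}\dd A .
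\]
In the first integral on the right, $pF^*/E$ is holomorphic on $\cU\cup\{|w|\ge1\}$, including $w=\infty$. By Stokes' theorem, each component of $\cR$ contributes
\[
\frac{\sqrt2}{2\ii}\int_{-N^{-2/5}}^{N^{-2/5}}\ee^{-Nv^2}\dd v\oint_{|w|=1}\frac pE\,F^*\frac{\dd w}{w}=\big(\cN+\OO(N^{-\infty})\big)\,\chi\,\frac pE\Big|_{w=\infty}.
\]
Only $\cR_0$ contributes, and the error is admissible by \eqref{exterior}.

In the second integral use
\[
D\,\ee^{-NV^2}=\frac1N\,\bar\partial B\,\ee^{-NV^2}-\frac1N\,\bar\partial\big(B\,\ee^{-NV^2}\big).
\]
The last term gives an integral over $\partial\cU$. There $|p/E|\,\ee^{-NV^2}\le CN^{1/2}\|p\|\exp(-N^{1/5}/2)$ by \eqref{pointwise}, and $|B|\le CN$.
\end{proof}

\subsection{The norming constants}

Define the real-analytic function
\begin{equation}\label{defb}
b(t):=\re\frac1{2\pi}\oint_{\Gamma_t}\frac{\bar\partial B_0}{\sqrt{\Delta Q}}\,|\dd z| .
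\end{equation}
Let ${\cal E}_n:=N^{-1}$ if $\tau\le C_1N^{-2/5}$, and ${\cal E}_n:=N^{-2}$ otherwise. Here $C_1$ is a large constant.

\begin{prop}\label{norming}
Uniformly for $s\ge-L$ and $\tau\le\delta$,
\[
\log h_n=\log\frac{\cN}{\se_n^2}+\frac{b(t)}N+\eps\,\omega\,r(s)-2\eps\sqrt{\omega_+\omega_-}\;q(s)\cos\vartheta_n+\OO(\eps^2\sd+{\cal E}_n).
\]
\end{prop}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the polynomials of degree less than $n$. Then
\begin{equation}\label{pythagoras}
p_n=\frac{P-\Pi P}{\se_nF(\infty)},\qquad h_n=\frac{\|P\|^2-\|\Pi P\|^2}{\se_n^2|F(\infty)|^2}.
\end{equation}
Apply \eqref{key} with $p=\Pi P$, for which the first term vanishes. The projection $\pr$ is at most two-to-one, so the Cauchy--Schwarz inequality, \eqref{B1} and \eqref{collarint} give
\begin{equation}\label{PiP}
\|\Pi P\|\le C\cN^{1/2}N^{-1}\big(1+\sd\,\eps^{-3/2}\big).
\end{equation}
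Since $\eps^{-3}\le CN$, it follows that $\|\Pi P\|^2\le C\cN(N^{-2}+\eps^2\sd)$.

Next apply \eqref{key} with $p=P$. The first term is $\cN F(\infty)$. In the integral we may replace $P$ by $\pr_*(1_\cU EF)$, by \eqref{Papprox}. Then $P/E$ becomes $F+G$, where $G$ comes from the other branch. We have $|F|\le C$ on $\cU$, and hence $|G|\le C\ee^{NV^2/2}$ by \eqref{V}.

The function $G$ vanishes unless $\pr$ fails to be injective on $\cU$. By the last statement of Lemma~\ref{flow}, for $\tau>C_1N^{-2/5}$ the outer collar lies in $\Omega$, at distance at least $c\tau$ from $\partial\Omega$. So in that range $G=0$.

The second term of \eqref{key} now splits into four parts.
\begin{itemize}
\item The part containing $\bar\partial B_1$ is $\OO(\cN\sd/(N\eps))=\OO(\cN\eps^2\sd)$, by \eqref{B1} and \eqref{collarint}.
\item The part containing $G\,\bar\partial B_0$ is $\OO(\cN{\cal E}_n)$.
\item The part containing $(F-1)\bar\partial B_0$ is $\OO(\cN\sd/N)$, by \eqref{Fbounds}.
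\item The remaining part is $N^{-1}\int_\cU\bar\partial B_0\,\ee^{-NV^2}\dd A$. By Laplace's method and \eqref{V}, its real part is $\cN(b(t)/N+\OO(N^{-2}))$.
\end{itemize}
Taking real parts,
\[
\|P\|^2=\cN\Big(\re F(\infty)+\frac{b(t)}N+\OO(\eps^2\sd+{\cal E}_n)\Big).
\]
Insert this into \eqref{pythagoras}. By Proposition~\ref{solve}, $F(\infty)=1+\eps(X_++X_-)+\OO(\eps^2\sd)$, and
\[
X_++X_-=2\sqrt{\omega_+\omega_-}\,q(s)\cos\vartheta_n-\omega r(s)
\]
is real and $\OO(\sd)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Formula \eqref{hn} is Proposition~\ref{norming}, because $N^{-1}=\OO(\eps^2)$.

For \eqref{pn}, fix a compact subset of $\Omega$ and choose $\eta$ so small that the set avoids $\{|z|\le2\eta\}$. On this set $\Pi P/E=\OO(N^{-1}\eps^{-3/2})=\OO(\eps^{3/2})$, by \eqref{exterior} and \eqref{PiP}. Hence Lemma~\ref{glue} and \eqref{pythagoras} give
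\[
\se_np_n/E=F/F(\infty)+\OO(\eps^{3/2}).
\]
Finally, by \eqref{defF}, the decay of $\mu$, and \eqref{moments},
\[
F(w)-F(\infty)=\frac1{2\pi\ii}\int\frac{w'}{w'-w}\,\mu\,\frac{\dd w'}{w'}=\eps\sum_\pm\frac{w_\pm X_\pm}{w-w_\pm}+\OO(\eps^2),
\]
where $w=\phi_t(z)=\phi(z)+\OO(\eps^2)$.
\end{proof}

\section{Summing the Norming Constants: Proof of Theorem \ref{main}}\label{sec4}

Let $n_1:=\lfloor N(t_c+\delta)\rfloor$. By \eqref{Z},
\[
\log\frac{Z_{n,N}}{n!}=\log\frac{Z_{n_1,N}}{n_1!}-\sum_{j=n}^{n_1-1}\log h_j .
\]
Let $s_j$ be the value of $s$ for degree $j$, so that $s_{j+1}-s_j=\omega\eps$. We sum the terms of Proposition~\ref{norming} one by one.

\emph{The errors.} We have $\sum_j\eps^2\ee^{-c(s_j)_+}=\OO(\eps)$ and $\sum_j{\cal E}_j=\OO(N^{-2/5})=\OO(\eps)$.

\emph{The term with $r$.} By Lemma~\ref{airylemma}, $r$ and $r'$ decay exponentially and $\TW_m(+\infty)=1$. Therefore
\[
-\sum_{j=n}^{n_1-1}\eps\,\omega\,r(s_j)=-\int_s^\infty r(s')\,\dd s'+\OO(\eps)=\log\TW_m(s)+\OO(\eps).
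\]

\emph{The term with $q$.} This is present only in case (T), where $w_+\ne w_-$. The phases $\vartheta_j$ form an arithmetic progression with difference $\arg(w_-/w_+)\notin2\pi{\mathbb Z}$, so the partial sums of $\cos\vartheta_j$ are bounded. Since $q$ is bounded and $q'$ is integrable on $[-L,\infty)$, summation by parts gives $\sum_j\eps\,q(s_j)\cos\vartheta_j=\OO(\eps)$.

\emph{The regular terms.} Let
\[
\Lambda(t):=\frac1{2\pi}\oint_{\Gamma_t}\log\Delta Q\;|\phi_t'|\,|\dd z|
\]
be the mean of $\log\Delta Q$ with respect to harmonic measure. The mean value property gives $\log\sa_t(\infty)^2=-\log\rho_t+\frac12\Lambda(t)$. Hence
\[
-2\log\se_n=-N\ell(t)+\log\rho_t-\tfrac12\Lambda(t).
\]
By the Euler--Maclaurin formula, the sum of $-2\log\se_j+b(j/N)/N$ over $n\le j<n_1$ is, up to $\OO(1/N)$, the increment from $t$ to $n_1/N$ of
\[
-N^2\!\int\!\ell+N\Big(\frac\ell2+\int\!\log\rho\Big)-\frac N2\int\!\Lambda-\frac{\ell'}{12}-\frac12\log\rho+\frac\Lambda4+\int\! b .
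\]
By \eqref{ellprime}, the bracket is constant and $-\ell'/12=\frac16\log\rho$. This proves \eqref{mainformula} with
\begin{equation}\label{Fj}
{\cal F}_0(t)=-\int_{t_c}^t\ell,\qquad {\cal F}_1(t)=-\frac12\int_{t_c}^t\Lambda,\qquad{\cal F}_2(t)=-\frac13\log\rho_t+\frac{\Lambda(t)}4+\int_{t_c}^tb .
\end{equation}
The constant $C_N$ collects the terms evaluated at $n_1$. \qed

\begin{remark}{\bf The regular terms.}
Let $t>t_c$. Consider the function equal to $2\re\Phi_t$ outside $\Gamma_t$, to $Q$ between $\partial\Omega$ and $\Gamma_t$, and to $\check Q$ elsewhere. It is $C^1$, subharmonic, at most $Q$, and harmonic where it is smaller than $Q$. It is therefore the obstacle function for mass $t$, and $\Gamma_t$ is the outer boundary of the droplet. Consequently, up to additive constants, $-{\cal F}_0$ is the weighted energy of the equilibrium measure $\sigma_t$ of mass $t$, and ${\cal F}_1=-\frac12\int\log\Delta Q\,\dd\sigma_t$. These are the first two terms predicted in \cite{ZW}.
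\end{remark}

\appendix

\section{Proof of Lemma \ref{flow}}\label{appA}

For univalent $f$ this is the short-time existence of weighted Laplacian growth from an analytic curve; compare \cite{HS}. The argument uses only $f'\ne0$, so we recall it.

For a Laurent series $u=\sum u_kw^k$ put ${\sf H}[u]:=u_0+2\sum_{k<0}u_kw^k$. If $u$ is real on the unit circle, then $\re{\sf H}[u]=u$ there. Consider the equation
\begin{equation}\label{PG}
\partial_tf_t=wf_t'\,{\sf H}_t,\qquad{\sf H}_t:={\sf H}\Big[\frac1{2|f_t'|^2\,\Delta Q(f_t)}\Big],\qquad f_{t_c}=f .
\end{equation}
We use the abstract Cauchy--Kovalevskaya theorem \cite{Nir,Nis}. Let ${\cal X}_\eta$, $0<\eta\le\eta_1$, be a decreasing scale of complex Banach spaces, and let $v_0\in{\cal X}_{\eta_1}$. Suppose that for all $\eta'<\eta$ the map ${\cal N}$ is holomorphic from a ball of fixed radius about $v_0$ in ${\cal X}_\eta$ into ${\cal X}_{\eta'}$, with norm and Lipschitz constant at most $C/(\eta-\eta')$. Then $\dot v={\cal N}(v)$, $v(t_c)=v_0$, has a unique solution with values in ${\cal X}_{\eta_1/2}$ that is holomorphic in $t$ near $t_c$.

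Take as unknowns $f_t$, $f_t'$ and their reflections in the unit circle, with the Banach algebra norms $\sum|u_k|\ee^{\eta|k|}$. Replace $\Delta Q(z)$ by its holomorphic extension in $(z,\bar z)$. The operator ${\sf H}$ is bounded in these norms, and $f'\,\Delta Q(f)$ has no zeros on the circle. So for small $\eta_1$ the right side of \eqref{PG} is holomorphic and bounded near the initial data. The equation for $f_t'$ costs one derivative, hence a factor $C/(\eta-\eta')$.

The theorem applies, and by uniqueness the reflection symmetry persists for real $t$. The equation preserves the form $f_t(w)=\rho_tw+\OO(1)$ with $\rho_t>0$. Since $f$ is locally univalent, the relation $f_t\circ\phi_t=\pr$ defines a conformal map $\phi_t$ close to the identity on a slightly smaller $\cR_0$. The normal speed of $\Gamma_t$ is $|f_t'|\re{\sf H}_t=|\phi_t'|/(2\Delta Q)$.

Let $\psi(t,\vartheta):=(\partial Q-\Phi_t')(f_t(w))$ for $w=\ee^{\ii\vartheta}$. By \eqref{Phit}, $\partial_t\Phi_t'=1/(wf_t')$ at this point. Together with \eqref{PG} this gives
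\[
\partial_t\psi+\ii{\sf H}_t\,\partial_\vartheta\psi=2\re{\sf H}_t\;\Delta Q\;\overline{wf_t'}-\frac1{wf_t'}=0 .
\]
Since $\psi$ is real-analytic and vanishes at $t=t_c$, it vanishes identically. So the gradient of $Q-2\re\Phi_t$ is zero on $\Gamma_t$. The $t$-derivative of $(Q-2\re\Phi_t)(f_t(w))$ is then $-2\log|w|=0$, so the function itself is zero on $\Gamma_t$ as well. \qed

\section{The Operator $H_s$}\label{appB}

The following facts are standard; see \cite{TW,CCG}. We include the short proof.

\begin{lemma}\label{airylemma}
For $s\ge-L$ we have $\|H_s\|\le\|H_{-L}\|<1$ and
\[
r(s)=\big((I-H_s^2)^{-1}H_sA_s\big)(0).
\]
The functions $q,q',r,r'$ are $\OO(\ee^{-s})$ on $[-L,\infty)$, and $\TW_m(s)\to1$ as $s\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{airy}, $\Ai_m$ is entire and real on $\RR$. It and each of its derivatives are $\OO(\ee^{-\re x})$ for bounded $\im x$. Thus $H_s$ is self-adjoint and Hilbert--Schmidt.

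The operator on $L^2(\RR)$ with kernel $\Ai_m(x+y+s)$ is a reflection composed with a unimodular Fourier multiplier, so it is unitary. Its compression to $L^2(0,\infty)$ is $H_s$. If $\|H_s\|=1$, some nonzero $\varphi\in L^2(0,\infty)$ has an image under this unitary operator that vanishes on $(-\infty,0)$. But the image is an entire function, so it is zero, a contradiction.

The kernel of $H_s^2$ is $\int_s^\infty\Ai_m(x+u)\Ai_m(y+u)\,\dd u$. Hence $\frac{\dd}{\dd s}H_s^2=-A_s\otimes A_s$. This shows that $\|H_s\|$ is nonincreasing in $s$, and that
\[
r(s)=\big\langle A_s,(I-H_s^2)^{-1}A_s\big\rangle_{L^2(0,\infty)}=\big(H_s(I-H_s^2)^{-1}A_s\big)(0).
\]
The decay statements follow from those for $\Ai_m$.
\end{proof}

\end{document}
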